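\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathrm M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Carleson theorem for rough singular integrals]{A polynomial Carleson theorem for rough singular integrals}
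\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximally modulated rough singular integral
\[
\cC_\Omega f(x)=\sup_{\deg P\le N}\ \sup_{0<r<R}\Big|\int_{r<|y|<R}f(x-y)\,\e^{iP(y)}\,\Omega\big(\tfrac{y}{|y|}\big)\frac{\mathrm dy}{|y|^d}\Big|
\]
is bounded on $L^p(\R^d)$, $1<p<\infty$, whenever $\Omega$ has zero average and lies in the Hardy space $H^1(S^{d-1})$, in particular when $\Omega\in L\log L$. This removes the smoothness assumption on $\Omega$ from the theorems of Sj\"olin and Zorin-Kranich. To our knowledge it is new even for linear phases and bounded $\Omega$. For $\Omega\in L^q(S^{d-1})$ we also obtain sparse domination and weighted estimates. The results follow from an abstract principle which bounds a Carleson operator by a single scale correlation of its kernel, and depends only logarithmically on the smoothness of the kernel.
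\end{abstract}

\maketitle

\section{Introduction and main results}

The classical theory of singular integrals has been extended in two quite different directions. In the first, one gives up the smoothness of the kernel. If $d\ge2$ and $\Omega$ has zero average on $S^{d-1}$, the rough homogeneous singular integral
\[
T_\Omega f(x)=\mathrm{p.v.}\int_{\R^d}f(x-y)\,\Omega\big(\tfrac{y}{|y|}\big)\frac{\mathrm dy}{|y|^d}
\]
is bounded on $L^p(\R^d)$, $1<p<\infty$, when $\Omega\in L\log L$ \cite{CZ}, and more generally when $\Omega\in H^1(S^{d-1})$ \cite{Con,RW}. For $\Omega\in L^q$, Conde-Alonso, Culiuc, Di Plinio and Ou \cite{CCDO} showed that $T_\Omega$ is controlled by the sparse forms
\[
\mathsf{PSF}_{\mathcal S;p_1,p_2}(f_1,f_2)=\sum_{Q\in\mathcal S}|Q|\,\langle f_1\rangle_{p_1,Q}\langle f_2\rangle_{p_2,Q},\qquad
\langle f\rangle_{p,Q}=\Big(\frac1{|Q|}\int_Q|f|^p\Big)^{1/p}.
\]
Here $\mathcal S$ is a sparse family of cubes: there are pairwise disjoint sets $E_Q\subset Q$ with $|E_Q|\ge c_d|Q|$, for a fixed small $c_d>0$.

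In the second direction the kernel stays smooth, but it is modulated by a phase which may be chosen anew at each point. Fix $N\ge1$, let $\cP$ be the space of real polynomials on $\R^d$ of degree at most $N$, and set
\begin{equation}\label{COmega}
\cC_\Omega f(x)=\sup_{P\in\cP}\ \sup_{0<r<R}\Big|\int_{r<|y|<R}f(x-y)\,\e^{iP(y)}\,\Omega\big(\tfrac{y}{|y|}\big)\frac{\mathrm dy}{|y|^d}\Big|.
\end{equation}
For $d=N=1$, the $L^p$ boundedness of this operator is the Carleson--Hunt theorem \cite{Car,Hunt}. For smooth $\Omega$ and $N=1$ it is due to Sj\"olin \cite{Sj}; see also \cite{PT,GTT}. The case of general $N$, a question of Stein, was settled by Lie \cite{Lie} on the line and by Zorin-Kranich \cite{ZK} for H\"older continuous kernels in all dimensions.

In this article we show that the two extensions can be made at the same time: $\cC_\Omega$ is bounded under the classical hypothesis $\Omega\in H^1(S^{d-1})$.

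For odd $\Omega$ this follows from the one-dimensional theorem by the method of rotations. The difficulty lies with even kernels, where neither of the two standard approaches to $T_\Omega$ applies. Calder\'on and Zygmund write $T_\Omega$ as a sum of compositions of Riesz transforms with odd singular integrals, but a phase which depends on $x$ does not pass through a composition. The method of Duoandikoetxea and Rubio de Francia \cite{DR} rests on the decay of the Fourier transform of the kernel. Fourier decay alone gives no gain for maximal modulations, as we explain in Remark \ref{remchirp}.

\subsection{Main results}
Our first result is the $L^p$ estimate.

\begin{theorem}\label{thmA}
Let $d\ge2$, $N\ge1$ and $1<p<\infty$. If $\Omega\in H^1(S^{d-1})$ has zero average, then
\[
\|\cC_\Omega f\|_p\le C_{d,N,p}\,\|\Omega\|_{H^1(S^{d-1})}\|f\|_p .
\]
\end{theorem}

Recall that $L^q(S^{d-1})\subset L\log L(S^{d-1})\subset H^1(S^{d-1})$ for $q>1$. In the plane, Theorem \ref{thmA} has a simple reformulation for multipliers. It separates the multipliers for which Carleson's theorem survives from the one in Fefferman's counterexample for double Fourier series \cite{F71}.

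\begin{corollary}\label{corA}
Let $m(\xi)=\mu(\arg\xi)$, $\xi\in\R^2$, where $\mu$ is absolutely continuous and $\mu'$ lies in the real Hardy space $H^1(\mathbb T)$; for instance, let $\mu$ be Lipschitz. Then for $1<p<\infty$ and Schwartz functions $f$,
\begin{equation}\label{multest}
\Big\|\sup_{\zeta\in\R^2}\big|\mathcal F^{-1}[m(\cdot-\zeta)\widehat f\,]\big|\Big\|_p\le C_p\big(\|\mu\|_\infty+\|\mu'\|_{H^1}\big)\|f\|_p .
\end{equation}
The estimate fails for every $p$ if $\|\mu'\|_{H^1}$ is replaced by $\|\mu'\|_{L^1}$.
\end{corollary}

Our second result is the analogue for \eqref{COmega} of the domination theorem of \cite{CCDO}.

\begin{theorem}\label{thmB}
Let $d\ge2$, $1<q\le\infty$, and let $\Omega\in L^q(S^{d-1})$ have zero average. Let $1<p_1,p_2<\infty$ with $p_1\ge q'$. Then for all bounded, compactly supported $f_1,f_2$,
\[
\int_{\R^d}\cC_\Omega f_1\,|f_2|\le C_{d,N,q,p_1,p_2}\,\|\Omega\|_{L^q(S^{d-1})}\sup_{\mathcal S}\mathsf{PSF}_{\mathcal S;p_1,p_2}(f_1,f_2).
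\]
\end{theorem}

\begin{corollary}\label{corB}
For $\Omega$ as in Theorem \ref{thmB}, the operator $\cC_\Omega$ is bounded on $L^t(w)$ whenever $q'<t<\infty$ and $w\in A_{t/q'}$. In particular, if $\Omega$ is bounded, this holds for all $1<t<\infty$ and $w\in A_t$.
\end{corollary}

\begin{proof}[Proof of Corollaries \ref{corA} and \ref{corB}]
The Fourier transform of $\mathrm{p.v.}\,\e^{il\arg y}|y|^{-2}$ is $2\pi(-i)^{|l|}|l|^{-1}\e^{il\arg\xi}$. If $\mu$ is a trigonometric polynomial, $m-\widehat\mu(0)$ is therefore the multiplier of $T_\Omega$ with
\[
\Omega(\e^{i\theta})=\frac1{2\pi}\sum_{l\ne0}i^{|l|}|l|\,\widehat\mu(l)\,\e^{il\theta}.
\]
This is a linear combination of rotations of $\mu'$ and of its conjugate function, so $\|\Omega\|_{H^1}\lesssim\|\mu'\|_{H^1}$. Theorem \ref{thmA} with $N=1$ gives \eqref{multest}, and general $\mu$ follow by density. If \eqref{multest} held with $\|\mu'\|_{L^1}$, mollification and Fatou's lemma would give a bound for $m(\xi)=\operatorname{sgn}(\xi_1\xi_2)$. This is false by \cite{F71}.

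By \cite[Proposition 6.4]{BFP}, the sparse forms with exponents $(p_1,p_2)$ are bounded on $L^t(w)\times L^{t'}(w^{1-t'})$ if $p_1<t<p_2'$ and $w\in A_{t/p_1}\cap RH_{(p_2'/t)'}$. Let $w\in A_{t/q'}$. Take $p_1=q'$ if $q<\infty$, and $p_1$ close to $1$ if $q=\infty$. By the self-improving properties of Muckenhoupt weights, the condition on $w$ holds once $p_2$ is close enough to $1$. Corollary \ref{corB} follows.
\end{proof}

The closest earlier results known to us restrict the phases. If the polynomials have no linear term, the operator has no modulation symmetry. That case was treated by Stein and Wainger \cite{SW} for smooth kernels and by Ding and Liu \cite{DL} for $\Omega\in H^1$. Becker \cite{Bec} adapted the proof of Carleson's theorem to a singular Radon transform along the paraboloid, with linear modulations ranging over suitable subspaces. Without modulations, sparse bounds for the maximal truncations of $T_\Omega$ are due to Di Plinio, Hyt\"onen and Li \cite{DHL}; see \cite{Lai,Wu} for recent work at the endpoint. Sparse bounds for Carleson operators with smooth kernels go back to \cite{DpL}.

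We prove no endpoint estimates. Theorem \ref{thmB} does not allow either exponent to equal $1$, as \cite{CCDO} does for $T_\Omega$, and we do not track the constants as $p_1,p_2\to1$.

\subsection{A remark on the proof and plan of the article}
We split the kernel into pieces of frequency $2^j$. Each piece is an average of kernels which become smooth after a linear change of variables, so \cite{ZK} bounds its Carleson operator uniformly in $j$. The whole problem is to obtain decay in $j$.

The decay comes from two ingredients. The first is Theorem \ref{thmC}, stated and proved in Section \ref{secABS}. It bounds the Carleson operator of a Lipschitz kernel by a power of a single scale correlation, losing only a power of the logarithm of the Lipschitz constant. Its proof follows the scheme of Fefferman \cite{F73}, as extended to polynomial phases in \cite{Lie,ZK}: we sort by density, pigeonhole the number of tops, and use the near orthogonality of separated trees. The cubes in Lemma \ref{lemdens} are those of the tree estimate of Lacey and Thiele \cite{LT}. We need no tiles, however, and we separate the trees by random sampling, in the manner of the isolation lemma of Valiant and Vazirani \cite{VV}. This makes the proof short enough to follow the dependence on the kernel.

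The second ingredient, in Section \ref{secRough}, is that the correlation is small for homogeneous kernels. Two translates of such a kernel are constant along two different pencils of lines. No nonconstant polynomial is the sum of two functions which are constant along these pencils.

Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{secA} and \ref{secB}. Appendix \ref{appmax} verifies an estimate for maximal truncations.

\subsection*{Notation}
Implicit constants depend only on $d$, $N$ and the Lebesgue exponents involved. We write $B_{x,s}$ for the ball with center $x$ and radius $2^s$, and $2^{s_Q}$ for the sidelength of a cube $Q$. The Hardy--Littlewood maximal operator is $\M$, and $\M_pf=(\M|f|^p)^{1/p}$.

\section{A maximal modulation principle}\label{secABS}

\subsection{The main structural assumptions}
For $k\in L^1(\R^d)$ and $s\in\Z$, let $k_s=2^{-sd}k(2^{-s}\cdot)$ and
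\[
T_s^Pf(x)=\int k_s(x-y)\,\e^{i(P(x)-P(y))}f(y)\dd y,\qquad
\cC[k]f=\sup_{P\in\cP}\,\sup_{a\le b}\Big|\sum_{s=a}^bT_s^Pf\Big|.
\]
In this section we assume that, for some $\Lambda\ge2$,
\begin{equation}\label{K}\tag{$\mathsf K$}
\supp k\subset B_{0,0},\qquad |k|\le1,\qquad \Lip(k)\le\Lambda,\qquad\int k=0 .
\end{equation}
The quantity that will be small in applications is the correlation
\begin{equation}\label{corr}
[k]=\int_{\R^d}\sup_{P\in\cP}\Big|\int_{\R^d}k(y+h)\,\overline{k(y)}\,\e^{iP(y)}\dd y\Big|\dd h .
\end{equation}
Clearly $[k]\lesssim1$. Expanding the square shows that
\begin{equation}\label{corr2}
\Big|\int k\,\e^{iP}\Big|^2\le[k],\qquad P\in\cP .
\end{equation}

For a ball $B$, let $\|P\|_B=\sup_{y,y'\in B}|P(y)-P(y')|$. This is a norm on $\cP$ modulo constants, a space whose dimension we call $\nu$. It increases with $B$. If $B\subset B'$ have radii $r,r'$, equivalence of norms gives
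\begin{equation}\label{growth}
\frac{r'}r\,\|P\|_B\lesssim\|P\|_{B'}\lesssim\Big(\frac{r'}r\Big)^N\|P\|_B .
\end{equation}
We also use the van der Corput estimate \cite[Proposition 2.1]{SW}: if $\psi$ is supported in a ball $B$ of radius $r$, then
\begin{equation}\label{vdC}
\Big|\int\psi\,\e^{iP}\Big|\lesssim r\Lip(\psi)\,|B|\,(1+\|P\|_B)^{-1/N}.
\end{equation}

\subsection{The statement}

\begin{theorem}\label{thmC}
Let $k$ satisfy \eqref{K} and put $\eta=[k]^{1/2}+\Lambda^{-1}$. Then
\[
\|\cC[k]\|_{L^2\to L^{2,\infty}}\lesssim(\log\Lambda)^3\,\eta^{1/6}.
\]
\end{theorem}

\begin{remark}\label{remchirp}
One cannot replace $[k]$ by $\|\widehat k\|_\infty$, even for $N=1$ and a single scale. Let $\chi\ge0$ be a bump function and $k(y)=\e^{i\Lambda|y|^2}\chi(y)$, so that $\|\widehat k\|_\infty\lesssim\Lambda^{-d/2}$. Let $f(y)=\e^{-i\Lambda|y|^2}\one_{|y|\le2}$. The phase of $k(x-y)f(y)$ is linear in $y$, and so $\sup_P|T_0^Pf(x)|\gtrsim1$ for $|x|\le1$. Subtracting $O(\Lambda^{-d/2})\chi$ from $k$ makes its integral vanish.
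\end{remark}

The supremum in $\cC[k]$ may be restricted to a countable set. By monotone convergence and linearization, Theorem \ref{thmC} reduces to the following proposition, applied to bounded subsets $G$ of a level set.

\begin{proposition}\label{proplin}
Let $G\subset\R^d$ be bounded and measurable. Let $x\mapsto(P_x,a(x),b(x))$ be a measurable map from $G$ to $\cP\times\Z^2$ with finitely many values, and let $-S\le a\le b\le S$. Put
\[
Tf(x)=\sum_{s=a(x)}^{b(x)}T_s^{P_x}f(x).
\]
Then there is $G'\subset G$ with $|G'|\ge|G|/2$ and $\|\one_{G'}T\|_{2\to2}\lesssim(\log\Lambda)^3\eta^{1/6}$.
\end{proposition}

We fix these data for the rest of the section.

\subsection{Tops and densities}
Consider pairs $(B,P)$, where $P\in\cP$ and $B$ is a ball of radius $2^t$ for an integer $t\ge-S$. Let
\[
E(B,P)=\{x\in G\cap B:\|P_x-P\|_B\le1\},
\]
and call the pair \emph{$n$-heavy} if $|E(B,P)|>2^{-n}|B|$. For each $n\ge1$, choose $n$-heavy pairs one at a time. At each step take a pair of largest radius among those whose set $E$ is disjoint from the sets already chosen. The process terminates, since $|G|<\infty$. Each chosen pair $(B',P')$ gives a \emph{top} $\m=(B_\m,P_\m)=(3B',P')$. Let $\mathcal M_n$ be the family of tops obtained at stages $1,\dots,n$. By disjointness,
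\[
\sum_{\m\in\mathcal M_n}|B_\m|\le3^d2^{n+1}|G|.
\]
With $K_n=3^d4^{n+1}$, Chebyshev's inequality shows that the set
\begin{equation}\label{Gprime}
G'=\Big\{x\in G:\sum_{\m\in\mathcal M_n}\one_{B_\m}(x)\le K_n\text{ for all }n\ge1\Big\}
\end{equation}
has measure at least $|G|/2$.

If $(B,P)$ is $n$-heavy, then $E(B,P)$ meets the set $E(B',P')$ of a chosen pair whose radius is at least that of $B$. Let $z$ be a common point. Comparing $P$ and $P'$ with $P_z$ and using \eqref{growth}, we see that the corresponding $\m\in\mathcal M_n$ satisfies
\begin{equation}\label{captured}
B\subset B_\m,\qquad\|P-P_\m\|_B\le C_0 ,
\end{equation}
with $C_0$ depending only on $d,N$. For $x\in G$, $|s|\le S$ and $n\ge1$, define
\[
\cG_n(x,s)=\big\{\m\in\mathcal M_n:\ B_{x,s}\subset B_\m,\ \|P_x-P_\m\|_{B_{x,s}}\le2^n+C_0\big\},
\]
and put $\cG_0(x,s)=\varnothing$. These sets increase with $n$ and decrease with $s$. For almost every $x\in G$ the set $E(B_{x,S},P_x)$ has positive measure, so $\cG_n(x,S)\ne\varnothing$ for large $n$. From \eqref{captured} we obtain the basic density bound:
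\begin{equation}\label{light}
\left.\begin{array}{l}\cG_{n-1}(x,s)=\varnothing,\quad B\supset B_{x,s},\\[2pt] \|P_x-P\|_{B_{x,s}}\le2^{n-1}\end{array}\right\}
\implies|E(B,P)|\le2^{1-n}|B| .
\end{equation}

\begin{lemma}\label{lemdens}
Let $n\ge1$, $R\ge1$ and $P\in\cP$. Let $U\subset G$ and $t:U\to[-S,S]\cap\Z$ be measurable, and suppose that
\[
\cG_{n-1}(x,t(x))=\varnothing,\qquad\|P_x-P\|_{B_{x,t(x)}}\le R\qquad(x\in U).
\]
Then $U$ is covered by pairwise disjoint dyadic cubes $J$, each meeting $U$, such that $t\ge s_J$ on $U\cap J$ and $|U\cap J|\lesssim R^\nu2^{-n}|J|$.
\end{lemma}

\begin{proof}
Take the maximal dyadic cubes $J$ which meet $U$ and satisfy $t\ge s_J$ on $U\cap J$. They are disjoint and cover $U$. The measure bound is trivial unless $R$ is smaller than a small multiple of $2^n$, which we assume.

The parent of $J$ contains a point $x_0\in U$ with $t(x_0)\le s_J$. Let $B=B_{x_0,s_J+C}$, with the integer $C=C(d)$ so large that $B\supset J$. For $x\in U\cap J$, \eqref{growth} gives
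\[
\|P_x-P\|_B\lesssim\|P_x-P\|_{B_{x,s_J}}\le R .
\]
Hence $U\cap J$ is covered by $O(R^\nu)$ sets $E(B,P')$ with $\|P'-P\|_B\lesssim R$. Each such $P'$ satisfies $\|P_{x_0}-P'\|_{B_{x_0,t(x_0)}}\le CR\le2^{n-1}$. Now apply \eqref{light} at $(x_0,t(x_0))$.
\end{proof}

\subsection{Two localized estimates}
Fix $n\ge1$. With $A=A(d,N)$ a large integer and $c=1/(2\nu N)$, put
\[
L=L_n=A\lceil n+\log_2\Lambda\rceil,\qquad\eta_n=\min\{\eta,\Lambda2^{-cn}\}.
\]
Note that $\Lambda^{-1}2^{-n}\le\eta_n\lesssim1$. Let $\cZ\subset\Z$ be a residue class modulo $L$. Our first estimate allows any phase, but only one scale at each point.

\begin{lemma}\label{lemscale}
Let $U\subset G$ and $t:U\to[-S,S]\cap\cZ$ be measurable, with $\cG_{n-1}(x,t(x))=\varnothing$ on $U$. Then the operator $Wf(x)=\one_U(x)T^{P_x}_{t(x)}f(x)$ satisfies $\|W\|_{2\to2}\lesssim\eta_n^{1/6}$.
\end{lemma}

\begin{proof}
Let $x,x'\in U$ with $s=t(x)\ge s'=t(x')$. The kernel of $WW^*$ at $(x,x')$ has modulus $2^{-sd}w_x(x')$, where
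\[
w_x(x')=2^{sd}\Big|\int k_s(x-y)\,\overline{k_{s'}(x'-y)}\,\e^{i(P_{x'}-P_x)(y)}\dd y\Big| .
\]
Set $w_x(x')=0$ for all other $x'$. Then $w_x\lesssim1$, and $w_x$ is supported in $B_{x,s+1}$. We claim that
\begin{equation}\label{wavg}
2^{-sd}\int w_x(x')\dd x'\lesssim\eta_n .
\end{equation}
Given the claim, symmetry and H\"older's inequality yield
\[
\|W^*g\|_2^2\le2\int_U|g(x)|\,2^{-t(x)d}\int w_x(x')|g(x')|\dd x'\dd x\lesssim\eta_n^{1/3}\int|g|\,\M_{3/2}g\lesssim\eta_n^{1/3}\|g\|_2^2 .
\]

By \eqref{corr}, the points $x'$ with $s'=s$ contribute at most $[k]$ to \eqref{wavg}. If $s'<s$, then $s'\le s-L$, and $k_s(x-\cdot)$ is constant on $B_{x',s'}$ up to an error $O(2^{-sd}\Lambda2^{-L})$. So \eqref{corr2} gives $w_x(x')\lesssim[k]^{1/2}+\Lambda2^{-L}$. The left side of \eqref{wavg} is thus $O(\eta)$.

On the other hand, \eqref{vdC} gives $w_x(x')\lesssim\Lambda(1+\|P_{x'}-P_x\|_{B_{x',s'}})^{-1/N}$. Apply Lemma \ref{lemdens}, with $P=P_x$, to the set of $x'\in U\cap B_{x,s+1}$ such that $t(x')\le s$ and $\|P_{x'}-P_x\|_{B_{x',t(x')}}\le R$. The cubes it produces have sidelength at most $2^s$, so this set has measure $O(R^\nu2^{-n}2^{sd})$. The left side of \eqref{wavg} is therefore $O(\Lambda R^{-1/N}+R^\nu2^{-n})$. The choice $R=2^{n/(2\nu)}$ completes the proof.
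\end{proof}

The second estimate allows many scales, but only one phase. It uses the maximal truncation
\begin{equation}\label{maxtrunc}
k^*f=\sup_{a\le b}\Big|\sum_{s\in\cZ\cap[a,b]}k_s*f\Big|,\qquad\|k^*f\|_2\lesssim\eta\|f\|_2 .
\end{equation}
This bound is verified in Appendix \ref{appmax}.

\begin{lemma}\label{lemphase}
Let $U\subset G$ be measurable and $P\in\cP$. For $x\in U$, let $\cI(x)$ be the intersection of $\cZ$ with a subinterval of $[-S,S]$, nonempty and depending measurably on $x$. Suppose that $t(x)=\min\cI(x)$ satisfies the hypotheses of Lemma \ref{lemdens} with $R=1$. Then the operator
\[
Vf(x)=\one_U(x)\sum_{s\in\cI(x)}k_s*f(x)
\]
satisfies $\|V\|_{2\to2}\lesssim\eta_n$.
\end{lemma}

\begin{proof}
The bound $O(\eta)$ follows from \eqref{maxtrunc}. Let $J$ be one of the cubes of Lemma \ref{lemdens}, and let $x\in U\cap J$, $x'\in J$. Every $s\in\cI(x)$ satisfies $s\ge s_J$, so
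\[
|k_s*f(x)-k_s*f(x')|\lesssim\Lambda2^{s_J-s}\,\M f(x').
\]
Hence $|Vf(x)|\lesssim\inf_J(k^*f+\Lambda\M f)$, and
\[
\|Vf\|_2^2\lesssim2^{-n}\sum_J\int_J(k^*f+\Lambda\M f)^2\lesssim\Lambda^22^{-n}\|f\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{proplin}}
Let $G'$ be as in \eqref{Gprime}.

\smallskip\noindent\textsc{Sorting the scales.}
For $x\in G'$ and integers $n\ge1$, $0\le\ell\le\log_2K_n$, consider the scales $s\in[a(x),b(x)]$ such that
\[
\cG_{n-1}(x,s)=\varnothing,\qquad2^\ell\le\#\cG_n(x,s)<2^{\ell+1}.
\]
By monotonicity they form an interval of integers. When it is nonempty we call it $[\alpha(x),\beta(x)]$. For almost every $x\in G'$, these intervals partition $[a(x),b(x)]$ as $(n,\ell)$ varies.

Fix $n$, $\ell$ and a residue class $\cZ$ modulo $L=L_n$. We will show that the scales in $\cZ\cap[\alpha(x),\beta(x)]$ contribute to $\one_{G'}T$ an operator of norm $O(\eta_n^{1/6})$. This suffices. Indeed, $\eta\ge\Lambda^{-1}$ gives $\eta_n\le\eta\min\{1,\Lambda^22^{-cn}\}$, and therefore
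\[
\sum_{n\ge1}(1+\log_2K_n)\,L_n\,\eta_n^{1/6}\lesssim(\log\Lambda)^3\eta^{1/6}.
\]

Put
\[
\cI(x)=\cZ\cap[\alpha(x)+L,\beta(x)-L].
\]
At most two elements of $\cZ\cap[\alpha(x),\beta(x)]$ lie outside $\cI(x)$, and Lemma \ref{lemscale} takes care of them. Let $G''$ be the set of $x\in G'$ for which $\cI(x)$ is defined and nonempty. It remains to prove that
\begin{equation}\label{interior}
T'f(x)=\one_{G''}(x)\sum_{s\in\cI(x)}T_s^{P_x}f(x)\quad\text{satisfies}\quad\|T'\|_{2\to2}\lesssim\eta_n .
\end{equation}

\smallskip\noindent\textsc{Isolating a top.}
Select each $\m\in\mathcal M_n$ independently with probability $2^{-\ell-2}$. For a selected $\m$, let $U_\m$ be the set of $x\in G''$ such that
\begin{equation}\label{isolate}
\m\in\cG_n(x,\beta(x)),\quad\text{and $\m$ is the only selected element of }\cG_n(x,\alpha(x)).
\end{equation}
The sets $U_\m$ are pairwise disjoint; let $U$ be their union. We have $\cG_n(x,\beta(x))\subset\cG_n(x,\alpha(x))$, and both sets have between $2^\ell$ and $2^{\ell+1}$ elements. So each $x\in G''$ belongs to $U$ with probability at least
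\[
2^\ell\cdot2^{-\ell-2}\big(1-2^{-\ell-2}\big)^{2^{\ell+1}}\ge\tfrac18 .
\]
Thus $\|T'f\|_2^2\le8\,\mathbb E\|\one_UT'f\|_2^2$, and it is enough to bound $\one_UT'$ for a fixed selection. From now on $\m,\m'$ denote selected tops.

If $x\in U_\m$ and $s\in\cI(x)$, then \eqref{isolate} and \eqref{growth} give
\begin{equation}\label{close}
\|P_x-P_\m\|_{B_{x,s}}\lesssim2^{s-\beta(x)}2^n\le2^{n-L}.
\end{equation}
In particular the left side is at most $1$, as $A$ is large. Summing the geometric series in \eqref{close}, we may replace $P_x$ by $P_\m$ on each $U_\m$ with a pointwise error $O(2^{n-L}\M f)=O(\eta_n\M f)$. We are left with $\sum_\m T_\m$, where
\[
T_\m f=\e^{iP_\m}V_\m(\e^{-iP_\m}f),\qquad V_\m f(x)=\one_{U_\m}(x)\sum_{s\in\cI(x)}k_s*f(x).
\]
By Lemma \ref{lemphase}, $\|V_\m\|_{2\to2}\lesssim\eta_n$.

\smallskip\noindent\textsc{Orthogonality.}
Let $g\in L^2$ and $g_\m=\e^{-iP_\m}g\one_{U_\m}$. Then $T_\m^*g=\e^{iP_\m}h_\m$, where
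\[
h_\m=V_\m^*g_\m=\sum_sh_{\m,s},\qquad h_{\m,s}(y)=\int_{\{x\in U_\m:\,s\in\cI(x)\}}\overline{k_s(x-y)}\,g_\m(x)\dd x .
\]
The diagonal terms of $\|\sum_\m T_\m^*g\|_2^2$ satisfy $\sum_\m\|h_\m\|_2^2\lesssim\eta_n^2\|g\|_2^2$.

Expand the off-diagonal terms into pairs of scales $(s,s')$, where $s$ belongs to $\m$ and $s'$ to $\m'$. By symmetry it suffices to estimate the sum over $s\ge s'$ and the sum over $s>s'$. Each is at most
\begin{equation}\label{cross}
\sum_{\m'}\int_{U_{\m'}}|g(x')|\sum_{\m\ne\m'}\sum_{s'\in\cI(x')}\Big|\int k_{s'}(x'-y)\,\e^{i(P_\m-P_{\m'})(y)}H(y)\dd y\Big|\dd x',
\end{equation}
where $H=\sum_{s\ge\sigma}h_{\m,s}$, with $\sigma=s'$ or $\sigma=s'+1$ respectively. Fix $\m\ne\m'$, $x'\in U_{\m'}$ and $s'\in\cI(x')$, and write $B=B_{x',s'}$.

We first show that $H$ is slowly varying on $B$. For $s\ge s'$, the Lipschitz constant of $h_{\m,s}$ on $B$ is $O(\Lambda2^{-s}\M g_\m(x'))$. Hence that of $H$ is $O(\Lambda2^{-s'}\M g_\m(x'))$. Let $\varphi$ be a smooth bump function adapted to $B$ with integral $1$. For $s\le s'$, the vanishing integral of $k$ gives $|\int\varphi h_{\m,s}|\lesssim2^{s-s'}\M g_\m(x')$. Since $H=h_\m-\sum_{s<\sigma}h_{\m,s}$, it follows that $|\int\varphi H|\lesssim\mathcal H_\m(x')$, where
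\[
\mathcal H_\m=\M h_\m+\M g_\m,\qquad\sum_\m\|\mathcal H_\m\|_2^2\lesssim\|g\|_2^2 .
\]
Altogether,
\begin{equation}\label{slow}
\sup_B|H|+2^{s'}\Lip(H|_B)\lesssim\Lambda\,\mathcal H_\m(x').
\end{equation}

We next show that the phase oscillates on $B$, unless $H$ vanishes there. If $H$ does not vanish on $B$, there are $x\in U_\m$ and $s\in\cI(x)$ with $s\ge s'$ and $B_{x,s}\cap B\neq\varnothing$. Then
\[
B_{x',\alpha(x')}\subset B\subset B_{x,s+2}\subset B_{x,\beta(x)}\subset B_\m .
\]
On the other hand, $\m\notin\cG_n(x',\alpha(x'))$, by \eqref{isolate} at $x'$. The inclusion in the definition of this set holds, so the condition on the phase must fail. In particular $\|P_{x'}-P_\m\|_{B_{x',\alpha(x')}}\ge1$. Now use \eqref{growth}, the bound $\|P_{x'}-P_{\m'}\|_B\le1$, and $s'-\alpha(x')\ge L$. We obtain
\begin{equation}\label{far}
x'\in B_\m,\qquad\|P_\m-P_{\m'}\|_B\gtrsim2^{s'-\alpha(x')}.
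\end{equation}

By \eqref{vdC}, \eqref{slow} and \eqref{far}, the inner integral in \eqref{cross} is
\[
O\big(\Lambda^22^{-(s'-\alpha(x'))/N}\,\one_{B_\m}(x')\,\mathcal H_\m(x')\big).
\]
Sum over $s'\ge\alpha(x')+L$, and use \eqref{Gprime} and the Cauchy--Schwarz inequality. We find that \eqref{cross} is at most a constant times
\[
\Lambda^22^{-L/N}\int_{G'}|g|\sum_\m\one_{B_\m}\mathcal H_\m\lesssim\Lambda^22^{-L/N}K_n^{1/2}\|g\|_2^2\lesssim\eta_n^2\|g\|_2^2 ,
\]
provided $A$ is large enough. This proves \eqref{interior}, and with it Proposition \ref{proplin} and Theorem \ref{thmC}.\qed

\section{Estimates for rough homogeneous kernels}\label{secRough}

From now on $d\ge2$. Fix a smooth $\phi\ge0$ supported in $[1/8,1/2]$ with $\sum_{s\in\Z}\phi(2^{-s}t)=1$ for $t>0$. Fix also a smooth $\varphi$ supported in $\{|y|\le1/16\}$ with integral $1$. Put $\psi=\varphi-2^{-d}\varphi(\cdot/2)$ and $\psi^j=2^{jd}\psi(2^j\cdot)$. For $\Omega\in L^1(S^{d-1})$ define
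\[
k_\Omega(y)=\Omega\big(\tfrac y{|y|}\big)\frac{\phi(|y|)}{|y|^d},\qquad k^0_\Omega=k_\Omega*\varphi,\qquad k^j_\Omega=k_\Omega*\psi^j\quad(j\ge1).
\]
Then $k_\Omega=\sum_{j\ge0}k_\Omega^j$ in $L^1$. All these kernels are supported in $\{1/16\le|y|\le9/16\}$, and by Young's inequality
\begin{equation}\label{young}
\|k_\Omega^j\|_q+2^{-j}\|\nabla k_\Omega^j\|_q\lesssim\|\Omega\|_q,\qquad1\le q\le\infty .
\end{equation}
For $j\ge1$, the kernel $k^j_\Omega$ has integral zero whether or not $\Omega$ does.

\subsection{A uniform estimate}
We use the theorem of Zorin-Kranich \cite{ZK} in the following form. Suppose that $|K(y)|\le|y|^{-d}$ and $|\nabla K(y)|\le|y|^{-d-1}$, and that the associated singular integral has $L^2$ norm at most $1$. Then the operator \eqref{COmega} with kernel $K$ is bounded on $L^p$, $1<p<\infty$, with norm depending only on $d,N,p$.

Let $\kappa\in C^1$ have integral zero and be supported in $\{1/16\le|y|\le1\}$. The theorem applies to a multiple of $\sum_s\kappa_s$. Smooth and sharp truncations of this kernel differ by $O(\|\kappa\|_\infty\M f)$, and so
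\begin{equation}\label{ZK}
\|\cC[\kappa]\|_{p\to p}\lesssim\|\kappa\|_{C^1},\qquad1<p<\infty .
\end{equation}

\begin{lemma}\label{lemunif}
For $1<p<\infty$ and $j\ge1$ we have $\|\cC[k^j_\Omega]\|_{p\to p}\lesssim\|\Omega\|_1$. The same holds for $j=0$ if $\Omega$ has zero average.
\end{lemma}

\begin{proof}
The case $j=0$ is immediate from \eqref{ZK}. For $j\ge1$, polar coordinates give
\[
k^j_\Omega=\int_{S^{d-1}}\Omega(\theta)\,\kappa^\theta\dd\theta,\qquad\kappa^\theta(y)=\int\psi^j(y-t\theta)\,\phi(t)\frac{\mathrm dt}t .
\]
It suffices to bound $\cC[\kappa^\theta]$ uniformly in $\theta$ and $j$. After a rotation, $\theta=e_1$. Let $D(y_1,y')=(y_1,2^{-j}y')$. Then
\[
(\det D)\,\kappa^\theta(Dy)=\int\psi(u,y')\,\frac{\phi(y_1-2^{-j}u)}{y_1-2^{-j}u}\dd u .
\]
This kernel has integral zero, is supported in $\{1/16\le|y|\le1\}$, and is bounded in $C^1$ uniformly in $j$. The map $D$ commutes with dilations and preserves $\cP$. So the claim follows from \eqref{ZK} by a change of variables.
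\end{proof}

\subsection{The correlation estimate}
In this subsection $\|P\|$ stands for $\|P\|_{B_{0,0}}$, and
\[
I_k(h,P)=\int k(y+h)\,\overline{k(y)}\,\e^{iP(y)}\dd y .
\]
The next lemma is where homogeneity is used. We reduce it to a lower bound for a mixed derivative, as is usual for oscillatory integral operators; compare \cite{CCW}.

\begin{lemma}\label{lempencil}
There is $c_1=c_1(d,N)>0$ such that for $\|\Omega\|_\infty\le1$ and $\lambda>0$,
\[
\int\sup_{\|P\|\ge\lambda}|I_{k_\Omega}(h,P)|\dd h\lesssim\lambda^{-c_1}.
\]
\end{lemma}

\begin{proof}
The integrand is bounded and vanishes for $|h|>1$, so we may assume that $\lambda$ is large. Put $\eps=\lambda^{-\gamma}$, for a small $\gamma=\gamma(d,N)>0$. It suffices to prove that
\begin{equation}\label{pointwise}
|I_{k_\Omega}(h,P)|\lesssim\eps^{1/N}+\eps^{-C}\mu^{-1/10}\qquad\text{if }\eps\le|h|\le1,\quad\mu:=\|P\|\ge\lambda ,
\end{equation}
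where $C$ depends only on $d,N$.

After a rotation, $h=-\tau e_1$ with $\eps\le\tau\le1$. Write $y=(y_1,\rho\omega)$ with $\rho>0$ and $\omega\in S^{d-2}$; if $d=2$ this means $\omega=\pm1$. For fixed $\omega$ we use the coordinates
\[
u=\frac{y_1}\rho,\quad v=\frac{y_1-\tau}\rho,\qquad\text{so that}\qquad\rho=\frac\tau{u-v},\quad y_1=\frac{\tau u}{u-v}.
\]
The direction of $y$ depends only on $(u,\omega)$, and that of $y+h$ only on $(v,\omega)$. Hence
\[
I_{k_\Omega}(h,P)=\int_{S^{d-2}}\iint_{u>v}a_\omega(u)\,b_\omega(v)\,\e^{i\Phi_\omega(u,v)}\,\Psi(u,v)\dd u\dd v\dd\omega .
\]
Here $|a_\omega|,|b_\omega|\le1$ and $\Phi_\omega(u,v)=P(y)$. The smooth function $\Psi$ collects the radial factors and the Jacobian.

Let $X=y\cdot\nabla$. Differentiating the formulas for $\rho$ and $y_1$ gives
\[
\partial_v=\frac{X}{u-v},\qquad\partial_u=-\frac{X-\tau\partial_1}{u-v},
\]
and consequently
\begin{equation}\label{mixed}
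\partial_u\partial_v\Phi_\omega=-\frac{\rho^2}{\tau^2}\,\mathcal LP,\qquad\mathcal L=(1+X-\tau\partial_1)X .
\end{equation}
The operator $X$ multiplies each homogeneous polynomial by its degree, and $\partial_1$ lowers the degree. So the kernel of $X$ consists of the constants, and $1+X-\tau\partial_1$ is invertible on $\cP$, uniformly for $\tau\le1$. It follows that $\sup_{|y|\le1}|\mathcal LP|\gtrsim\mu$. By the sublevel set estimate for polynomials \cite[Proposition 2.2]{SW}, the set
\[
Z=\{|y|\le1:\ \rho<\eps\ \text{ or }\ |\mathcal LP(y)|<\eps\mu\}
\]
has measure $O(\eps^{1/N})$.

Tile the $(u,v)$ plane by squares of side $\sigma=\mu^{-2/5}$. Since $\gamma$ is small, $\sigma\le\eps/4$. For fixed $\omega$, call a square \emph{good} if it contains a point $(u_0,v_0)$, $u_0>v_0$, whose image $y$ satisfies $|y|\le1$ and $y\notin Z$. Returning to the variable $y$, we see that all the other squares contribute $O(|Z|)$ to $I_{k_\Omega}(h,P)$.

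On a good square, $|u|+|v|\lesssim\eps^{-1}$ and $u-v\ge\eps/2$. Hence $|\Psi|+|\nabla\Psi|\lesssim\eps^{-C}$ there, and the third derivatives of $\Phi_\omega$ are $O(\eps^{-C}\mu)$. By Taylor's formula,
\begin{align*}
\Phi_\omega(u,v)={}&\Phi_\omega(u,v_0)+\Phi_\omega(u_0,v)-\Phi_\omega(u_0,v_0)\\
&+\Gamma(u-u_0)(v-v_0)+O(\eps^{-C}\mu\sigma^3),
\end{align*}
where $|\Gamma|\ge\eps^3\mu$ by \eqref{mixed}. Absorb the first three terms into $a_\omega$ and $b_\omega$, freeze $\Psi$ at $(u_0,v_0)$, and apply Plancherel's theorem. The integral over the square is then at most a constant times
\[
\eps^{-C}\big(\sigma|\Gamma|^{-1/2}+\sigma^2(\sigma+\mu\sigma^3)\big)\lesssim\eps^{-C-2}\sigma^2\mu^{-1/10}.
\]
The good squares have total area $O(\eps^{-2})$. Summing over them and integrating in $\omega$ gives \eqref{pointwise}, with a larger $C$.
\end{proof}

\begin{lemma}\label{lemcorr}
There is $c_2=c_2(d,N)>0$ such that $[k_\Omega^j]\lesssim2^{-c_2j}$ for all $j\ge1$ and $\|\Omega\|_\infty\le1$.
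\end{lemma}

\begin{proof}
Write $k=k^j_\Omega$ and let $\lambda=2^{j/(d+2)}$. We have
\[
I_k(h,P)=\iint\psi^j(z)\,\overline{\psi^j(z')}\,I_{k_\Omega}\big(h-z+z',P(\cdot+z')\big)\dd z\dd z' .
\]
Here $\|\psi^j\|_1\lesssim1$, and $\|P(\cdot+z')\|$ is comparable to $\|P\|$. By Lemma \ref{lempencil}, the polynomials with $\|P\|\ge\lambda$ contribute $O(\lambda^{-c_1})$ to $[k]$.

For the remaining polynomials we use Fourier decay. Integration by parts along rays gives
\[
|\widehat{k_\Omega}(\xi)|\lesssim\int_{S^{d-1}}(1+|\theta\cdot\xi|)^{-2}\dd\theta\lesssim|\xi|^{-1}.
\]
Since $|\widehat{\psi^j}(\xi)|\lesssim2^{-j}|\xi|$, we get $\|\widehat k\|_\infty\lesssim2^{-j}$. Let $\chi$ be a fixed smooth cutoff equal to $1$ on $B_{0,0}$. If $\|P\|\le\lambda$, the Fourier transform of $\chi\e^{iP}$ is $O(\lambda^{d+1}(1+|\xi|)^{-d-1})$. Thus
\[
\sup_{\|P\|\le\lambda}|I_k(h,P)|\lesssim\lambda^{d+1}\int\Big|\int k(y+h)\,\overline{k(y)}\,\e^{i\xi\cdot y}\dd y\Big|\frac{\mathrm d\xi}{(1+|\xi|)^{d+1}} .
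\]
As a function of $h$, the inner integral is supported in $|h|\le2$ and has $L^2$ norm at most $\|\widehat k\|_\infty\|k\|_2\lesssim2^{-j}$. So these polynomials contribute $O(\lambda^{d+1}2^{-j})=O(\lambda^{-1})$ to $[k]$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{secA}

The main result of this section is the following decay estimate.

\begin{proposition}\label{propdecay}
Let $1<q\le\infty$ and $1<p<\infty$. There is $\eps=\eps(d,N,p,q)>0$ such that for every $\Omega\in L^q(S^{d-1})$ with zero average,
\[
\|\cC[k^j_\Omega]\|_{p\to p}\lesssim2^{-\eps j}\|\Omega\|_q,\qquad j\ge0 .
\]
\end{proposition}

\begin{proof}
We may assume that $q<\infty$ and $\|\Omega\|_q=1$. By Lemma \ref{lemunif} we may also assume that $j\ge1$. For a small $\gamma>0$, write $\Omega=\Omega'+\Omega''$ with $\Omega'=\Omega\one_{|\Omega|\le2^{\gamma j}}$. Then $\|\Omega''\|_1\le2^{-\gamma(q-1)j}$, and Lemma \ref{lemunif} bounds $\cC[k^j_{\Omega''}]$ on $L^2$ by a constant times this quantity.

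By \eqref{young}, a fixed multiple of $2^{-\gamma j}k^j_{\Omega'}$ satisfies \eqref{K} with $\Lambda=2^j$. We may take $c_2\le1$ in Lemma \ref{lemcorr}. That lemma and Theorem \ref{thmC} give
\[
\|\cC[k^j_{\Omega'}]\|_{L^2\to L^{2,\infty}}\lesssim j^3\,2^{\gamma j}\,2^{-c_2j/12}.
\]
With $\gamma=c_2/24$, we conclude that the weak $(2,2)$ norm of $\cC[k_\Omega^j]$ decays exponentially in $j$. Marcinkiewicz interpolation with Lemma \ref{lemunif} proves the proposition for $p\ne2$. One more interpolation gives $p=2$.
\end{proof}

Let $\M_\Omega f(x)=\sup_{r>0}r^{-d}\int_{|y|<r}|\Omega(y/|y|)f(x-y)|\dd y$. By the method of rotations, $\|\M_\Omega\|_{p\to p}\lesssim\|\Omega\|_1$. The space $\cP$ is invariant under $y\mapsto x-y$. Comparing sharp and smooth truncations, we get for bounded, compactly supported $f$
\begin{equation}\label{sumj}
\cC_\Omega f\le C\,\M_\Omega f+\sum_{j\ge0}\cC[k^j_\Omega]f .
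\end{equation}
Proposition \ref{propdecay} therefore proves Theorem \ref{thmA} for such $f$, with $\|\Omega\|_\infty$ in place of $\|\Omega\|_{H^1}$.

We pass to $H^1$ by the familiar rescaling of atoms. An atom is a function $a$ with zero average which is supported in a cap of radius $r\le2$ and satisfies $|a|\le r^{1-d}$. Every $\Omega\in H^1(S^{d-1})$ with zero average is a sum $\sum\lambda_ia_i$ of atoms with $\sum|\lambda_i|\lesssim\|\Omega\|_{H^1}$; see \cite{CTW}. So it suffices to bound $\cC_a$ uniformly over atoms.

If $r\ge1/2$, the bounded case applies. Otherwise, assume that the cap is centered at $e_1$, and put
\[
K(y)=a(y/|y|)|y|^{-d},\qquad D(y_1,y')=(y_1,ry'),\qquad\widetilde K(y)=r^{d-1}K(Dy).
\]
The kernel $\widetilde K$ is homogeneous of degree $-d$ and supported in the cone $|y'|\le2y_1$. On this cone $|Dy|$ and $|y|$ are comparable. Thus $\widetilde K(y)=\widetilde a(y/|y|)|y|^{-d}$ with $\|\widetilde a\|_\infty\lesssim1$, and
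\[
\int_{S^{d-1}}\widetilde a=\int_{\R^{d-1}}\widetilde K(1,y')\dd y'=\int_{\R^{d-1}}K(1,y')\dd y'=\int_{S^{d-1}}a=0 .
\]
Changing variables, and comparing the truncations in $|Dy|$ and in $|y|$, we find
\[
(\cC_af)\circ D\le\cC_{\widetilde a}(f\circ D)+C\,\M(f\circ D).
\]
The bounded case now gives $\|\cC_af\|_p\lesssim\|f\|_p$.

Finally, let $f\in L^p$, and let $f_n$ be its truncations in height and support. At every point where $\M_\Omega f<\infty$, dominated convergence gives $\cC_\Omega f\le\liminf\cC_\Omega f_n$. Fatou's lemma completes the proof of Theorem \ref{thmA}.\qed

\section{Proof of Theorem \ref{thmB}}\label{secB}

Normalize $\|\Omega\|_q=1$. By H\"older's inequality $\M_\Omega f\lesssim\M_{p_1}f$, and $\M_{p_1}$ satisfies the standard sparse bound with exponents $(p_1,1)$. In view of \eqref{sumj}, it is enough to show that for some $\delta>0$ and every $j\ge0$,
\begin{equation}\label{sparsej}
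\int\cC[k^j_\Omega]f_1\,|f_2|\lesssim2^{-\delta j}\sup_{\mathcal S}\mathsf{PSF}_{\mathcal S;1\cdot p_1,p_2}(f_1,f_2).
\end{equation}
We use a stopping time argument. As in \cite{Ler}, we interpolate a decaying $L^p$ bound with an $L^\infty$ bound which grows linearly in $j$.

Write $k=k^j_\Omega$. By monotone convergence we may restrict all scales to $[-S,S]$. For a dyadic cube $Q$, let $\cC_Qf$ be $\one_Q$ times the supremum defining $\cC[k]f$, restricted to $-S\le a\le b\le s_Q$. This function depends only on $f\one_{3Q}$, and it vanishes if $s_Q<-S$.

\begin{lemma}\label{lemiter}
Every dyadic cube $Q$ contains pairwise disjoint dyadic cubes $J$ with $\sum|J|\le|Q|/2$ such that
\[
\int\cC_Qf_1\,|f_2|\le C2^{-\delta j}|Q|\,\langle f_1\rangle_{p_1,3Q}\langle f_2\rangle_{p_2,Q}+\sum_J\int\cC_Jf_1\,|f_2| .
\]
\end{lemma}

\begin{proof}
We may assume that $f=f_1\one_{3Q}$ satisfies $\langle f\rangle_{p_1,3Q}=1$. Consider the open set
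\[
E=\{\M_{p_1}f>C_1\}\cup\{\cC[k]f>C_1\}.
\]
By Lemma \ref{lemunif}, $|E|\le|Q|/2$ if $C_1$ is large, independently of $j$. Let $J$ range over the maximal dyadic cubes contained in $Q\cap E$. The parent of each $J$ contains a point $x_J\notin E$. Define $F=\cC_Qf$ on $Q\setminus E$, and
\[
F(x)=\sup_{P\in\cP}\ \sup_{s_J<a\le b\le s_Q}\Big|\sum_{s=a}^bT_s^Pf(x)\Big|,\qquad x\in J .
\]
Then $\cC_Qf_1\le F+\sum_J\cC_Jf_1$ on $Q$. Since $F\le\cC[k]f$, Proposition \ref{propdecay} gives
\begin{equation}\label{Fsmall}
\langle F\rangle_{p_1,Q}\lesssim2^{-\eps j}.
\end{equation}

We claim that $F\lesssim j+1$ on $Q$. This is clear outside $E$. Let $x\in J$ and $s>s_J$. By \eqref{young}, H\"older's inequality and $p_1\ge q'$,
\[
\int|k_s(x-y)-k_s(x_J-y)|\,|f(y)|\dd y\lesssim\min\{1,2^{j+s_J-s}\}\,\M_{p_1}f(x_J).
\]
The factor $\e^{iP(x)}$ in $T_s^Pf(x)$ is unimodular and independent of $s$. Summing over $s>s_J$, we obtain
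\[
F(x)\le\cC[k]f(x_J)+C(j+1)\M_{p_1}f(x_J)\lesssim j+1 ,
\]
as claimed. Together with \eqref{Fsmall}, this gives $\langle F\rangle_{p_2',Q}\lesssim2^{-\delta j}$ for some $\delta>0$, because $p_2'<\infty$. H\"older's inequality concludes the proof.
\end{proof}

Start with the dyadic cubes of side $2^S$ which meet the support of $f_2$, and iterate Lemma \ref{lemiter}. The iteration stops after finitely many generations, when all sidelengths are below $2^{-S}$. The sets $Q\setminus\bigcup J$ associated with the cubes $Q$ that occur are pairwise disjoint and have measure at least $|Q|/2$. So the cubes $3Q$ form a sparse family. This proves \eqref{sparsej} and Theorem \ref{thmB}.\qed

\appendix

\section{Verification of \eqref{maxtrunc}}\label{appmax}

We follow the argument of \cite{DR}. By \eqref{K} and \eqref{corr2},
\[
|\widehat k(\xi)|\lesssim\min\{|\xi|,\,[k]^{1/2},\,\Lambda|\xi|^{-1}\}.
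\]
Let $m(\xi)=\sum_{s\in\cZ}\widehat k(2^s\xi)$. For each $\xi$, at most one $s\in\cZ$ satisfies $2^{-L/2}<2^s|\xi|<2^{L/2}$. Hence
\[
\|m\|_\infty\lesssim[k]^{1/2}+\Lambda2^{-L/2}\lesssim\eta .
\]
Let $\chi$ be smooth, equal to $1$ for $|\xi|\le1$, and supported in $|\xi|\le2$. For $a\in\cZ$ put $r_a=2^{a-L/2}$, and write
\[
\sum_{s\in\cZ,\,s\ge a}\widehat k(2^s\xi)=\chi(r_a\xi)\,m(\xi)+e_a(\xi),
\]
where
\[
e_a(\xi)=(1-\chi(r_a\xi))\sum_{s\in\cZ,\,s\ge a}\widehat k(2^s\xi)-\chi(r_a\xi)\sum_{s\in\cZ,\,s\le a-L}\widehat k(2^s\xi).
\]
The bounds on $\widehat k$ give $|e_a(\xi)|\lesssim\Lambda2^{-L/2}\min\{r_a|\xi|,(r_a|\xi|)^{-1}\}$, so that $\sum_a|e_a|^2\lesssim\eta^2$. Each sum in the definition of $k^*f$ is a difference of two tails, and therefore
\[
k^*f\lesssim\M\big(\mathcal F^{-1}[m\widehat f\,]\big)+\Big(\sum_{a\in\cZ}\big|\mathcal F^{-1}[e_a\widehat f\,]\big|^2\Big)^{1/2}.
\]
Now \eqref{maxtrunc} follows from the maximal theorem and Plancherel's theorem.

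\begin{thebibliography}{99}

\bibitem{Bec} L. Becker, \emph{A degree one Carleson operator along the paraboloid}, preprint (2023).

\bibitem{BFP} F. Bernicot, D. Frey, and S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on-Zygmund theory}, Anal. PDE \textbf{9} (2016), 1079--1113.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.

\bibitem{CCW} A. Carbery, M. Christ, and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. \textbf{12} (1999), 981--1015.

\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{CTW} L. Colzani, M. H. Taibleson, and G. Weiss, \emph{Maximal estimates for Ces\`aro and Riesz means on spheres}, Indiana Univ. Math. J. \textbf{33} (1984), 873--889.

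\bibitem{CCDO} J. M. Conde-Alonso, A. Culiuc, F. Di Plinio, and Y. Ou, \emph{A sparse domination principle for rough singular integrals}, Anal. PDE \textbf{10} (2017), 1255--1284.

\bibitem{Con} W. C. Connett, \emph{Singular integrals near $L^1$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 163--165.

\bibitem{DHL} F. Di Plinio, T. Hyt\"onen, and K. Li, \emph{Sparse bounds for maximal rough singular integrals via the Fourier transform}, Ann. Inst. Fourier \textbf{70} (2020), 1871--1902.

\bibitem{DpL} F. Di Plinio and A. K. Lerner, \emph{On weighted norm inequalities for the Carleson and Walsh-Carleson operator}, J. Lond. Math. Soc. (2) \textbf{90} (2014), 654--674.

\bibitem{DL} Y. Ding and H. Liu, \emph{$L^p$ boundedness of Carleson type maximal operators with nonsmooth kernels}, Tohoku Math. J. \textbf{63} (2011), 255--267.

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. \textbf{84} (1986), 541--561.

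\bibitem{F71} C. Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. \textbf{77} (1971), 191--195.

\bibitem{F73} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. (2) \textbf{98} (1973), 551--571.

\bibitem{GTT} L. Grafakos, T. Tao, and E. Terwilleger, \emph{$L^p$ bounds for a maximal dyadic sum operator}, Math. Z. \textbf{246} (2004), 321--337.

\bibitem{Hunt} R. A. Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. \textbf{7} (2000), 361--370.

\bibitem{Lai} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, preprint arXiv:2508.17737.

\bibitem{Ler} A. K. Lerner, \emph{A weak type estimate for rough singular integrals}, Rev. Mat. Iberoam. \textbf{35} (2019), 1583--1602.

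\bibitem{Lie} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. (2) \textbf{192} (2020), 47--163.

\bibitem{PT} M. Pramanik and E. Terwilleger, \emph{A weak $L^2$ estimate for a maximal dyadic sum operator on $\R^n$}, Illinois J. Math. \textbf{47} (2003), 775--813.

\bibitem{RW} F. Ricci and G. Weiss, \emph{A characterization of $H^1(\Sigma_{n-1})$}, Proc. Sympos. Pure Math. \textbf{35}, Part 1 (1979), 289--294.

\bibitem{Sj} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. \textbf{9} (1971), 65--90.

\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. \textbf{8} (2001), 789--800.

\bibitem{VV} L. G. Valiant and V. V. Vazirani, \emph{NP is as easy as detecting unique solutions}, Theoret. Comput. Sci. \textbf{47} (1986), 85--93.

\bibitem{Wu} Y. Wu, \emph{Sparse bounds for maximal rough singular integrals}, preprint arXiv:2609.03751.

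\bibitem{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, Adv. Math. \textbf{386} (2021), 107832.

\end{thebibliography}

\end{document}
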